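\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\N{{\rm N}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\e{\varepsilon}
\def\bv{{\bf v}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Zariski density of rational points\\ on random diagonal conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over any number field, and for any $d$, a positive proportion of the conic bundles $P_1(t)x^2+P_2(t)y^2=P_3(t)z^2$ with $\deg(P_i)=d$ have a Zariski dense, and even non-thin, set of rational points. The base can have any dimension. In place of Schinzel's Hypothesis we use a theorem on almost prime values of polynomials with conditions on Legendre symbols, which we prove by combining a sieve with Ramsey theory.
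\end{abstract}

\section*{Introduction}

Skorobogatov and Sofos proved an averaged form of Schinzel's Hypothesis \cite{SS23}, refined it by conditions on Legendre symbols \cite[Thm.~1.1]{SS24}, and deduced that a positive proportion of diagonal conic bundles over $\P^1_\Q$ have a rational point. Frei and Sofos \cite{FS} have since established the Hasse principle for 100\% of these surfaces. These arguments average over the coefficients, so they only see fibres whose height is bounded in terms of the height $H$ of the equation. On each surface they find finitely many soluble fibres: a small power of $H$ in \cite[Thm.~1.5]{FS}. Schinzel's Hypothesis implies much more, namely that rational points are Zariski dense as soon as they exist \cite{CTS82,CTSD}.

In this paper we prove unconditionally that for every number field $k$ and every $d\geq1$ a positive proportion of the equations
\begin{equation}\label{intro}
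P_1(t)x^2+P_2(t)y^2=P_3(t)z^2,\qquad \deg(P_i)=d,
\end{equation}
define varieties on which {\em the $k$-points are Zariski dense}. Here $t$ can stand for any number of variables. Moreover, the set of $k$-points is not thin, and for infinitely many $B$ the proportion of soluble fibres among the integral fibres of height at most $B$ exceeds a fixed power of $1/\log B$, see Corollary \ref{conic}.

For conic bundle surfaces with a rational point, Zariski density is known when there are at most seven degenerate geometric fibres, by the unirationality theorem of Koll\'ar and Mella \cite{KM}; see \cite{CGM} for results with eight fibres. This covers (\ref{intro}) for $d\leq2$. Over $\Q$ it is also known when all degenerate fibres lie over rational points \cite{BMS,HSW}, and Achenjang and Woo \cite{AW} allow one further fibre over an imaginary quadratic point. For $d\geq3$ these cases account for 0\% of the equations (\ref{intro}). Over a base of higher dimension there are special unirational examples of large degree \cite{MM}, but unirationality is not expected in general, cf.~\cite{DJR}. The circle method applies when the number of variables is exponentially large in $d$, see \cite{DS}.

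In the first section we state our substitute for Schinzel's Hypothesis, Theorem \ref{main}, and apply it to conic bundles. The idea of its proof is as follows. A sieve makes finitely many polynomials take almost prime values, but says nothing about the residue classes of the largest prime factors. We sift all the members of a large finite grid in a linear system of polynomials at once. The conditions at the smaller prime factors can then be met by multiplying the polynomials by bounded constants. The number of large prime factors of each value is bounded independently of the grid. Whatever these primes are, Ramsey theory finds three members of the grid for which the remaining conditions hold. There are only finitely many possible outcomes, so one of them occurs infinitely often.

The second section contains the combinatorial part of this argument, see Proposition \ref{ramsey}. Ramsey-type theorems have been applied to power residues since Schur \cite{Sch} and Brauer \cite{Br}. Solubility conditions are treated as a linear system over $\F_2$ in \cite[Cor.~1.3]{SS24}, where the unknowns are Legendre symbols between prime values.

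In the last section we carry out the sieve and prove Theorem \ref{main}. The passage from one member of each finite configuration to a positive proportion of all tuples is modelled on Maynard's \cite[Thm.~1.2]{Ma}. We also show that for {\em every} polynomial $P(t)$ with $P(0)=1$ the surface $x^2-ay^2=P(t)$ has Zariski dense $k$-points for all $a$ in a subgroup of finite index in $k^\times$, see Proposition \ref{chat}.

The proportion that we obtain is very small. We do not prove Zariski density for 100\% of the locally soluble equations, nor weak approximation, and the equality of the three degrees in (\ref{intro}) is essential to the method.

\section{Almost prime values with quadratic residue conditions}

Let $k$ be a number field of degree $\nu$ with ring of integers $\O$. Fix a $\Z$-basis of $\O$ containing $1$. The {\em height} of an element of $\O$ is the maximum of the absolute values of its coordinates. The height of a polynomial or of a tuple is the maximum of the heights of its coefficients or entries. We denote the height by $|\cdot|$.

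Fix $d\geq1$ and write $t=(t_1,\ldots,t_s)$. Let $V\subset\O[t]$ be either the module of polynomials of degree at most $d$, where $s\geq1$, or the module of forms of degree $d$, where $s\geq2$. A subset of $V^n$ has {\em positive lower density} if for all large $H$ it contains at least a fixed positive proportion of the elements of height at most $H$.

For an odd prime ideal $\p$ we write $\leg{\cdot}{\p}$ for the Legendre symbol of $\O/\p$, with values in $\{0,\pm1\}$, and we extend it multiplicatively in the denominator. For $i\neq j$ put $\e_{ij}=1$ if $i<j$, and $\e_{ij}=-1$ if $i>j$.

\begin{theo}\label{main}
Let $n\geq3$. There are a constant $C$ and a set $\mathcal M\subset V^n$ of positive lower density with the following property. Every $(P_1,\ldots,P_n)\in\mathcal M$ can be written as $P_i=a_iQ_i$, where the $Q_i\in V$ have degree $d$ and are pairwise coprime in $k[t]$, and the $a_i$ are positive integers whose Hilbert symbols $(a_i,a_j)_p$ equal $1$ for all $i,j$ and all primes $p$. For infinitely many $B\in\mathbb N$ there are at least $B^{\nu s}(\log B)^{-C}$ points $m\in\O^s$ with $|m|\leq B$ such that
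\begin{itemize}
\item[\rm(i)] $Q_1(m),\ldots,Q_n(m)$ are pairwise coprime, and each has at most $C$ prime ideal factors;
\item[\rm(ii)] $Q_i(m)\equiv1\bmod 8a_1\cdots a_n$, and $Q_i(m)Q_j(m)$ is totally positive, for all $i,j$;
\item[\rm(iii)] for each $i$ and each prime $\p\mid Q_i(m)$, the symbol $\leg{\e_{ij}P_j(m)}{\p}$ has the same value for all $j\neq i$.
\end{itemize}
\end{theo}

The proof occupies Sections \ref{s2} and \ref{s3}.

\subsection*{Diagonal conic bundles}

An integral $k$-variety $X$ has the {\em Hilbert property} if $X(k)$ is not thin in the sense of Serre. This implies that $X(k)$ is Zariski dense. We use two known results.
\begin{itemize}
\item A thin subset of $k^s$ contains $O(B^{\nu(s-1/2)}\log B)$ points of $\O^s$ of height at most $B$. This is Cohen's theorem \cite[\S13.1, Thm.~1]{S97}.
\item Let $X\to Y$ be a dominant morphism of integral $k$-varieties. If the points of $Y(k)$ whose fibres are integral varieties with the Hilbert property form a non-thin set, then $X$ has the Hilbert property \cite[Thm.~1.1]{BFP}.
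\end{itemize}
Equation (\ref{intro}) is the case $n_1=n_2=n_3=c_1=c_2=c_3=1$ of the next statement.

\begin{cor}\label{conic}
Let $n_1>0$, $n_2>0$, $n_3\geq0$ be integers of the same parity, and let $n=n_1+n_2+n_3$. Let $I_1,I_2,I_3$ be a partition of $\{1,\ldots,n\}$ into sets of these cardinalities, and let $c_1,c_2,c_3\in\O$ be non-zero. Then for $(P_1,\ldots,P_n)$ in a subset of $V^n$ of positive lower density the equation
\begin{equation}\label{bundle}
c_1\prod_{j\in I_1}P_j(t)\,x^2+c_2\prod_{j\in I_2}P_j(t)\,y^2=c_3\prod_{j\in I_3}P_j(t)\,z^2
\end{equation}
defines a geometrically integral variety $X\subset\A^s_k\times\P^2_k$ with the Hilbert property. In particular, $X(k)$ is Zariski dense. For infinitely many $B$ there are at least $B^{\nu s}(\log B)^{-C}$ points $m\in\O^s$ with $|m|\leq B$ such that the fibre $X_m$ is a smooth conic with a $k$-point.
\end{cor}
{\em Proof.} Multiplying one polynomial indexed by $I_1$ by $c_1c_3$, and one indexed by $I_2$ by $c_2c_3$, preserves positive lower density. This reduces us to the case $c_1=c_2=c_3=1$. Write $F_h=\prod_{j\in I_h}P_j$.

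We are free to renumber the polynomials. If the $n_h$ are odd, we list $I_1$, then $I_3$, then $I_2$. If they are even, we list one element of $I_1$, then $I_3$, then the rest of $I_1$, then $I_2$. In both cases, for $i\in I_h$ we have
\begin{equation}\label{signs}
\prod_{j\notin I_h}\e_{ij}=1\quad\text{if }h=1,2,\qquad\qquad
\prod_{j\notin I_h}\e_{ij}=-1\quad\text{if }h=3.
\end{equation}
Take $(P_1,\ldots,P_n)\in\mathcal M$ and $m$ as in Theorem \ref{main}. By (ii) the conic $X_m$ is smooth. Let us show that it is everywhere locally soluble.

At a real place all the $P_j(m)$ have the same sign. Since the $n_h$ have the same parity, the three numbers $F_h(m)$ have the same sign, so $X_m$ is soluble there.

If $\p\mid2a_1\cdots a_n$, then each $Q_j(m)$ is a square in $k_\p$ by (ii). Over $k_\p$ the conic is therefore isomorphic to $b_1x^2+b_2y^2=b_3z^2$, where $b_h=\prod_{j\in I_h}a_j$. This conic is already soluble over $\Q_p$, where $\p\mid p$, because $(b_1b_3,b_2b_3)_p=1$.

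Suppose that $\p\mid Q_i(m)$, where $i\in I_h$. By (i) and (ii) the $P_j(m)$ with $j\neq i$ are units at $\p$. The complement of $I_h$ has an even number of elements, so (iii) shows that $\prod_{j\notin I_h}\e_{ij}P_j(m)$ is a square in $k_\p$. By (\ref{signs}) this product is the value at $m$ of $F_2F_3$, $F_1F_3$, $-F_1F_2$ for $h=1,2,3$, respectively. Thus $X_m$ has a $k_\p$-point with $x=0$, $y=0$, $z=0$, respectively.

At all other primes $X_m$ has good reduction. The Hasse--Minkowski theorem now gives $X_m\simeq\P^1_k$, which proves the last statement. The variety $X$ is geometrically integral because the $F_h$ are non-zero and coprime. By Cohen's theorem our points $m$ form a non-thin set, so $X$ has the Hilbert property by the second result quoted above. \hfill$\Box$

\begin{rem}{\rm
Let $k=\Q$ and let $V$ consist of binary forms. By (i) the points $m$ are primitive. Hence a positive proportion of the surfaces (\ref{intro}) in $\P^1\times\P^2$ have $\gg B^2(\log B)^{-C}$ soluble fibres over points of $\P^1(\Q)$ of height at most $B$, for infinitely many $B$. When there are three non-split closed fibres, Serre's upper bound \cite{S90} is $O(B^2(\log B)^{-3/2})$.}
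\end{rem}

\section{A Ramsey theorem for Legendre symbols}\label{s2}

Fix $n\geq3$. For $K\in\mathbb N$ let $\Lambda=\Lambda_K=\{1,\ldots,K\}^{n-1}$. The {\em density} of a subset $A\subset\Lambda$ is $\#A/\#\Lambda$.

Let $\ell_1,\ldots,\ell_L$ be distinct prime numbers, and let $\Gamma$ be the subgroup of $\Q^\times/(\Q^\times)^2$ that they generate. We represent its elements by square-free positive integers. The group of characters $\widehat\Gamma$ is an $\F_2$-vector space, which we write additively. An ideal $\q\subset\O$ coprime to $2\ell_1\cdots\ell_L$ defines a character
$$\varphi(\q)=\leg{\cdot}{\q}\in\widehat\Gamma.$$

Consider elements $N_v=N_0+\lambda(v)$ of $\O$, where $\lambda\colon\Z^{n-1}\to\O$ is a homomorphism. Throughout this section we assume that the $N_v$, for $v\in\Lambda$, are pairwise coprime and coprime to $2\ell_1\cdots\ell_L$.

Let $r\in\mathbb N$. We say that $A\subset\Lambda$ is {\em $r$-independent} if the prime ideals dividing each $N_v$, $v\in A$, can be separated into two classes, called {\em small} and {\em large}, so that
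\begin{itemize}
\item each $N_v$ has at most $r$ large prime factors;
\item for every $A_0\subset A$ with $\#A_0\leq n+2$, the characters $\varphi(\p)$, where $\p$ ranges over the small primes dividing $\prod_{v\in A_0}N_v$, are linearly independent.
\end{itemize}

\begin{prop}\label{ramsey}
For any $r\in\mathbb N$ and $\delta>0$ there is an integer $K$, depending only on $n,r,\delta$, with the following property. If $A\subset\Lambda_K$ is $r$-independent and has density at least $\delta$, then there are affinely independent points $v_1,\ldots,v_n\in A$ and elements $a_1,\ldots,a_n\in\Gamma$ such that, for each $i$ and each prime $\p\mid N_{v_i}$, the symbol
$$\leg{\e_{ij}a_jN_{v_j}}{\p}$$
has the same value for all $j\neq i$.
\end{prop}

It is important that $K$ depends neither on $L$ nor on the number of small primes. The proof needs two lemmas.

\subsection*{Colourings of directions}

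A {\em homogeneous $R$-colouring} is a map $c\colon\Z^{n-1}\to\{1,\ldots,R\}$ such that $c(y)=c(y')$ implies $c(hy)=c(hy')$ for all positive integers $h$. Suppose that such a colouring $c_v$ is given for each point $v$ of a set $A\subset\Lambda$. We call $(v_1,\ldots,v_n)\in A^n$ {\em balanced} if its entries are affinely independent and, for each $i$, the colour $c_{v_i}(\e_{ij}(v_j-v_i))$ is the same for all $j\neq i$.

We use the theorem of Furstenberg and Katznelson \cite{FK}: if $\delta>0$, the set $Z\subset\Z^{n-1}$ is finite, and $K$ is large enough, then every subset of $\Lambda_K$ of density at least $\delta$ contains $w+hZ$ for some $w\in\Z^{n-1}$ and some positive integer $h$.

\begin{lem}\label{balanced}
For any $\delta>0$ and $R\in\mathbb N$ there is an $\alpha(\delta,R)>0$ such that the following holds when $K$ is large in terms of $n,\delta,R$. For any $A\subset\Lambda$ of density at least $\delta$ and any homogeneous $R$-colourings $(c_v)_{v\in A}$, there are at least $\alpha(\delta,R)(\#\Lambda)^n$ balanced $n$-tuples.
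\end{lem}
{\em Proof.} We first find one balanced $n$-tuple. By Ramsey's theorem there is an integer $b$ such that any colouring of the edges of the complete graph on $b$ vertices with $R$ colours has a monochromatic complete subgraph on $n$ vertices. Put $f_i=(i,i^2,\ldots,i^{n-1})$ for $1\leq i\leq b$. Any $n$ of these points are affinely independent. Define the {\em type} of $v\in A$ as the edge colouring
$$\{i,j\}\longmapsto c_v(f_j-f_i),\qquad 1\leq i<j\leq b.$$
The points of some type have density at least $\delta R^{-b^2}$. For large $K$ we can therefore find $w$ and $h\geq1$ such that $w+hf_1,\ldots,w+hf_b$ belong to $A$ and have the same type. Let $u_1<\cdots<u_n$ be the vertices of a monochromatic complete subgraph for this type, and put $v_i=w+hf_{u_i}$. Each vector $\e_{ij}(v_j-v_i)$ is of the form $h(f_{u'}-f_u)$, where $u<u'$ are vertices of this subgraph. By homogeneity $(v_1,\ldots,v_n)$ is balanced.

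We now average, following Varnavides \cite{V}. Put $\delta'=2^{-n}\delta$ and fix $K_0$ such that the previous paragraph applies to subsets of $\Lambda_{K_0}$ of density at least $\delta'$. Consider the maps $g(y)=w+Jy$, where $w$ is an integer vector in $(-K,K]^{n-1}$ and $J$ is a non-singular integer matrix with entries in $[1,K/(nK_0)]$. For large $K$ there are $\gg K^{(n-1)^2}$ such matrices.

Given $J$, $y\in\Lambda_{K_0}$ and $v\in A$, exactly one $w$ satisfies $g(y)=v$. Thus, for fixed $J$, the average over $w$ of the density of $g^{-1}(A)\cap\Lambda_{K_0}$ is $\#A/(2K)^{n-1}\geq2\delta'$. Hence this density is at least $\delta'$ for a proportion at least $\delta'$ of the vectors $w$. This gives $\gg K^{n(n-1)}=(\#\Lambda)^n$ maps $g$.

For each of these maps, $g^{-1}(A)\cap\Lambda_{K_0}$ contains an $n$-tuple $(y_i)$ which is balanced for the homogeneous colourings $c_{g(y)}\circ J$. Then $(g(y_i))$ is balanced in $A$. Since the $y_i$ and their images determine $g$, each balanced $n$-tuple in $A$ arises from at most $K_0^{n(n-1)}$ maps. \hfill$\Box$

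\subsection*{Relations between characters}

Let $A$ be $r$-independent. For $v\in A$ let $E_v$ be the $\F_2$-vector space whose basis is the set of primes dividing $N_v$. We identify its elements with the square-free ideals dividing $N_v$, so that $\varphi\colon E_v\to\widehat\Gamma$ is linear. Write
$$E_v=S_v\oplus T_v,\qquad W_v=\varphi(E_v),$$
where $S_v$ is spanned by the small primes and $T_v$ by the large ones. For $u\neq v$ the subspaces $\varphi(S_u)\subset W_u$ and $\varphi(S_v)\subset W_v$ have codimension at most $r$, and their intersection is zero. Hence
\begin{equation}\label{2r}
\dim(W_u\cap W_v)\leq2r.
\end{equation}
A {\em relation} on $(v_1,\ldots,v_n)\in A^n$ is a family $\q_i\in E_{v_i}$ such that $\sum_i\varphi(\q_i)=0$. We say that it {\em lies in} a subspace $U\subset\widehat\Gamma$ if $\varphi(\q_i)\in U$ for all $i$.

\begin{lem}\label{relations}
For any $\alpha>0$ there is a $\beta(\alpha)>0$, depending also on $n$ and $r$, such that the following holds when $K$ is large in terms of $n,r,\alpha$. Let $A'\subset A$ and let $U\subset\widehat\Gamma$ be a subspace. If at least $\alpha(\#\Lambda)^n$ elements of $(A')^n$ have a relation which does not lie in $U$, then there is a $\psi\in\widehat\Gamma\setminus U$ such that $\{v\in A':\psi\in W_v\}$ has density at least $\beta(\alpha)$.
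\end{lem}
{\em Proof.} For each of the given $n$-tuples $\bv$ choose a relation $(\q_i(\bv))$ which does not lie in $U$. Label the elements of each $T_v$ by distinct integers from $1$ to $2^r$. Sort the tuples according to an index $i$ with $\varphi(\q_i(\bv))\notin U$, and according to the labels of the $T$-components of $\q_1(\bv),\ldots,\q_n(\bv)$. Put $\alpha'=\alpha/(n2^{rn})$. After permuting the coordinates, we obtain a set $\mathcal T\subset(A')^n$ with at least $\alpha'(\#\Lambda)^n$ elements such that for all $\bv\in\mathcal T$ we have $\varphi(\q_1(\bv))\notin U$ and
$$\q_i(\bv)=\sigma_i(\bv)+\tau_i(v_i),$$
where $\sigma_i(\bv)\in S_{v_i}$, while $\tau_i(v_i)\in T_{v_i}$ depends only on $i$ and $v_i$.

A {\em box} is a pair $(\bv,\bv')\in\Lambda^n\times\Lambda^n$ such that $\prod_i\{v_i,v_i'\}\subset\mathcal T$. Applying the Cauchy--Schwarz inequality once in each coordinate shows that there are at least $(\alpha')^{2^n}(\#\Lambda)^{2n}$ boxes, cf.~\cite{E}. At most $2n^2(\#\Lambda)^{2n-1}$ of them have a repeated entry. Put $\beta=\frac12(\alpha')^{2^n}$. For large $K$ there is thus a $\bv\in\mathcal T$ which occurs in at least $\beta(\#\Lambda)^n$ boxes $(\bv,\bv')$ with $2n$ distinct entries. In these boxes $v_1'$ takes at least $\beta\#\Lambda$ values. It is enough to show that $\psi=\varphi(\q_1(\bv))$ belongs to $W_{v_1'}$ for each such box.

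Put ${\bf w}=(v_1',v_2,\ldots,v_n)$ and fix $i\geq2$. Add the relations on the four tuples with first entry $v_1$ or $v_1'$, with $i$-th entry $v_i$ or $v_i'$, and with the other entries as in $\bv$. Each $\tau$-term occurs an even number of times, so these terms cancel. What remains involves only the small primes at $n+2$ distinct points of $A$. By $r$-independence its component in $S_{v_i}$ vanishes, that is, $\sigma_i(\bv)=\sigma_i({\bf w})$. Thus $\q_i(\bv)=\q_i({\bf w})$ for all $i\geq2$. Comparing the relations on $\bv$ and ${\bf w}$ gives $\psi=\varphi(\q_1({\bf w}))\in W_{v_1'}$. \hfill$\Box$

\medskip

\noindent{\em Proof of Proposition} \ref{ramsey}. Put $R=3^{2^{3r}}$ and define
$$\delta_0=\delta,\qquad \delta_{e+1}=\beta(\alpha(\delta_e,R))\quad\text{for }0\leq e\leq2r.$$
Take $K$ so large that Lemmas \ref{balanced} and \ref{relations} apply with all these parameters, and that $\delta_{2r+1}\#\Lambda\geq2$.

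For a subspace $U\subset\widehat\Gamma$ let $A_U=\{v\in A:U\subset W_v\}$. Let $e\leq2r+1$ be the largest integer for which there is a subspace $U$ of dimension $e$ such that $A_U$ has density at least $\delta_e$. Such an integer exists, as we can take $U=0$. By (\ref{2r}) we have $e\leq2r$. Fix a corresponding $U$.

For $v\in A_U$ let $E_v'=\{\q\in E_v:\varphi(\q)\in U\}$. Since $\varphi$ is injective on $S_v$, we have $\dim E_v'\leq r+e\leq3r$. Therefore
$$c_v(y)=\left(\leg{\lambda(y)}{\q}\right)_{\q\in E_v'}$$
takes at most $R$ values. Numbering these values, we get an $R$-colouring, which is homogeneous because the symbol is multiplicative. By Lemma \ref{balanced} there are at least $\alpha(\delta_e,R)(\#\Lambda)^n$ balanced $n$-tuples in $A_U$. If each of them had a relation not lying in $U$, Lemma \ref{relations} would give a $\psi\notin U$ such that $A_{U+\F_2\psi}$ has density at least $\delta_{e+1}$. This contradicts the choice of $e$. So there is a balanced $n$-tuple $(v_1,\ldots,v_n)$ in $A_U$ all of whose relations lie in $U$.

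It remains to choose the $a_j$. For $i\neq j$ define a character of $E_{v_i}$ by
$$\chi_{ij}(\q)=\leg{\e_{ij}N_{v_j}}{\q}=\leg{\lambda(\e_{ij}(v_j-v_i))}{\q}.$$
The second equality holds because $\q\mid N_{v_i}$. Since our tuple is balanced, the restriction of $\chi_{ij}$ to $E_{v_i}'$ does not depend on $j$. For each $i$ let $\chi_i$ be any one of the characters $\chi_{ij}$. Then $\chi_{ij}\chi_i$ is trivial on $E_{v_i}'$.

Fix $j$, and consider the character $\prod_{i\neq j}\chi_{ij}\chi_i$ of $\bigoplus_{i\neq j}E_{v_i}$. An element of the kernel of $\varphi\colon\bigoplus_{i\neq j}E_{v_i}\to\widehat\Gamma$ is a relation with trivial $j$-th term, so its components belong to the $E_{v_i}'$. Thus our character is trivial on this kernel. It is therefore the pullback of a character of $\widehat\Gamma$, that is, of an element $a_j\in\Gamma$. For $i\neq j$ and $\p\mid N_{v_i}$ this means that
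$$\leg{a_j}{\p}=\chi_{ij}(\p)\chi_i(\p),\quad\text{hence}\quad\leg{\e_{ij}a_jN_{v_j}}{\p}=\chi_i(\p).$$
The right hand side does not depend on $j$. \hfill$\Box$

\section{The sieve}\label{s3}

We call a polynomial over $\O$ {\em primitive} if its coefficients generate the unit ideal. Two elementary bounds will be used repeatedly. A non-zero polynomial of degree at most $e$ over a field vanishes on at most a proportion $e/\#Z$ of the points with coordinates in a finite set $Z$. Next, if $\p$ lies above the prime number $p$, then the proportion of the elements of $\O$ of height at most $B\in\mathbb N$ which lie in a given class modulo $\p$ is at most
\begin{equation}\label{class}
1/p+1/B.
\end{equation}
To see this, fix all coordinates except that of the basis element $1$.

\begin{lem}\label{sieve}
For every $\kappa\geq1$ there is an $\eta=\eta(\kappa)\in(0,1)$ with the following property. Let $F\in\O[t]$ be primitive, with $\nu\deg(F)\leq\kappa$. Let $M\in\mathbb N$ be divisible by all primes $p\leq2\kappa$, and let $m^0\in\O^s$ satisfy $F(m^0)\equiv1\bmod M$. Let $\mathcal S$ be the set of $m\equiv m^0\bmod M$ with $|m|\leq B$ such that $F(m)$ is coprime to all prime numbers $p<B^\eta$. Then for all large $B$ we have
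$$\#\mathcal S\gg B^{\nu s}(\log B)^{-\kappa}.$$
Moreover, if $Q$ divides $F$ in $\O[t]$, and $\q$ is a product of $w$ distinct prime ideals with $\N\q\leq B^{1/4}$, then
\begin{equation}\label{prob}
\frac{\#\{m\in\mathcal S:\q\mid Q(m)\}}{\#\mathcal S}\leq\frac{2\deg(Q)^w}{\N\q}.
\end{equation}
\end{lem}
{\em Proof.} For $p\nmid M$ let $g(p)$ be the proportion of $m\in(\O/p)^s$ for which $F(m)$ is not a unit. Put $g(p)=0$ for $p\mid M$, and extend $g$ multiplicatively. At most $\nu$ primes lie above $p$, so $g(p)\leq\min\{\kappa/p,1/2\}$. Hence
\begin{equation}\label{dim}
\prod_{y\leq p<z}(1-g(p))^{-1}\ll_\kappa\left(\frac{\log z}{\log y}\right)^\kappa\qquad(2\leq y<z).
\end{equation}
Let $q\leq B^{1/4}$ be a square-free positive integer with no prime factor less than $B^\eta$. For large $B$ it is coprime to $M$. Consider the points $m\equiv m^0\bmod M$ with $|m|\leq B$ in a fixed class modulo $q$, and put $Y=(2B/(Mq))^{\nu s}$. For square-free $e\leq B^{1/8}$, the number of these points with $e\mid\N_{k/\Q}(F(m))$ is $g(e)Y+r_e$, where $r_e=O(Yeq/B)$.

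Under the hypothesis (\ref{dim}), the fundamental lemma of the sieve \cite[Thm.~6.9]{FI} says that if $u=1/(8\eta)\geq9\kappa+1$, then the number of these points which belong to $\mathcal S$ is
$$\big(1+O_\kappa(\exp(-u))\big)Y\Pi+O\Big(\sum_{e\leq B^{1/8}}|r_e|\Big),\quad\text{where}\quad\Pi=\prod_{p<B^\eta}(1-g(p)).$$
The last error term is $O(YB^{-1/2})$, whereas $\Pi\gg(\log B)^{-\kappa}$ by (\ref{dim}). We can thus choose $\eta$ in terms of $\kappa$ alone so that for large $B$ this number is between $\frac34Y\Pi$ and $\frac54Y\Pi$.

The case $q=1$ gives the bound for $\#\mathcal S$. Comparing with this case, we see that each class modulo $q$ contains at most $2q^{-\nu s}\#\mathcal S$ elements of $\mathcal S$. To prove (\ref{prob}), let $q$ be the product of the prime numbers dividing $\N\q$. If one of them is less than $B^\eta$, the left hand side is zero. Otherwise we use that $Q$ is primitive, so that $\q\mid Q(m)$ holds for at most a proportion $\deg(Q)^w/\N\q$ of the classes modulo $q$. \hfill$\Box$

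\subsection*{A grid of polynomials}

We choose the parameters in the following order. Put
$$\gamma=\frac1{96d(n+2)},\qquad r=\frac{\nu d+1}{\gamma},\qquad\delta=2^{-\nu-1}.$$
Let $K$ be given by Proposition \ref{ramsey}, and let $\Lambda=\Lambda_K$. Put $\kappa=\nu d\,\#\Lambda$ and $\eta=\eta(\kappa)$. Choose $L$ so that
\begin{equation}\label{L}
2^{1-L}\sum_{1\leq w\leq1/\eta}\big(\kappa\log(1/\eta)\big)^w\leq\frac14.
\end{equation}
By Dirichlet's theorem we can find primes $\ell_1,\ldots,\ell_L$, unramified in $k$, such that $\ell_j\equiv1\bmod4\ell_1\cdots\ell_{j-1}$. Let $\Gamma$ be the group that they generate. Quadratic reciprocity gives
\begin{equation}\label{hilb}
(a,a')_p=1\quad\text{for all }a,a'\in\Gamma\text{ and all primes }p.
\end{equation}
Finally, let $M$ be a positive multiple of $8(\ell_1\cdots\ell_L)^n$ which is divisible by all primes $p\leq8\kappa$. All these choices depend only on $k$, $d$ and $n$.

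To ${\bf G}=(G_0,\ldots,G_{n-1})\in V^n$ we attach the polynomials
$$Q_v=t_1^d+M\Big(G_0+\sum_{i=1}^{n-1}v^{(i)}G_i\Big),\qquad v=(v^{(1)},\ldots,v^{(n-1)})\in\Lambda.$$
The coefficient of $t_1^d$ in $Q_v$ is congruent to $1$ modulo $M$, so it is non-zero. We call $\bf G$ {\em admissible} if each $Q_v$ is primitive and, for all $u\neq v$, the resultant $R_{uv}\in\O[t_2,\ldots,t_s]$ of $Q_u$ and $Q_v$ with respect to $t_1$ is non-zero. The $Q_v$ are then pairwise coprime in $k[t]$.

\begin{lem}\label{adm}
The admissible tuples form a subset of $V^n$ of positive lower density.
\end{lem}
{\em Proof.} Let $u\neq v$. When $\bf G$ ranges over $(V\otimes_\O k)^n$, the pair $(Q_u,Q_v)$ takes every value in $(V\otimes_\O k)^2$. One of these values is $(t_1^d,t_1^d+1)$, or $(t_1^d,t_1^d+t_2^d)$ in the case of forms. Thus $R_{uv}=0$ defines a proper closed subset, which has density zero.

Now choose $\bf G$ of height at most $H$ uniformly at random. A prime $\p$ dividing all coefficients of $Q_v$ lies above some $p\nmid M$, so $p>8\kappa$. Given $G_1,\ldots,G_{n-1}$, this divisibility puts each coefficient of $G_0$ in a fixed class modulo $\p$, and there are at least two coefficients. By (\ref{class}), the probability that this happens for some $v$ and some $p\leq H$ is at most
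$$\nu\,\#\Lambda\sum_{p>8\kappa}\frac4{p^2}\leq\frac12.$$
The coefficient of $t_1^d$ in $Q_v$ is non-zero and has norm $O(H^\nu)$, so it has $O(1)$ prime factors with $p>H$. Each of them divides a given second coefficient with probability $O(1/H)$. Hence $\bf G$ is admissible with probability at least $1/2-o(1)$. \hfill$\Box$

\begin{prop}\label{good}
Let $\bf G$ be admissible. Let $\mathcal S$ be the set attached in Lemma \ref{sieve} to $F=\prod_{v\in\Lambda}Q_v$, to $M$, and to $m^0=(1,0,\ldots,0)$. For all large $B$, at least one third of the points $m\in\mathcal S$ have the following property: the elements $N_v=Q_v(m)$, $v\in\Lambda$, are pairwise coprime, and $\Lambda$ has an $r$-independent subset of density at least $1/2$.
\end{prop}
{\em Proof.} The polynomial $F$ is primitive by Gauss's lemma, and $N_v\equiv1\bmod M$ for all $m\equiv m^0\bmod M$. We choose $m=(m_1,\ldots,m_s)\in\mathcal S$ uniformly at random and bound the probabilities of three bad events. Implied constants can depend on $\bf G$.

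{\em Common factors.} Suppose that $\p$ divides $N_u$ and $N_v$, where $u\neq v$. Then $\p$ lies above some $p\geq B^\eta$ and divides $R_{uv}(m_2,\ldots,m_s)$. This resultant vanishes for $O(B^{\nu(s-1)})$ points $m$. When it does not vanish, it has $O(1)$ prime factors of norm at least $B^\eta$. For large $B$ none of them divides the coefficient of $t_1^d$ in $Q_u$. Hence, given $m_2,\ldots,m_s$ and $\p$, the element $m_1$ lies in one of at most $d$ classes modulo $\p$. By (\ref{class}) there are $O(B^{\nu s-\eta})$ such points in all. Thus the $N_v$ fail to be pairwise coprime with probability $o(1)$.

{\em Too many small primes.} Call $\p$ small if $\N\p\leq B^\gamma$, and large otherwise. For large $B$ we have $0<|\N_{k/\Q}(N_v)|\leq B^{\nu d+1}$, so $N_v$ has at most $r$ large prime factors. Let $\mathfrak s_v$ be the product of the distinct small primes dividing $N_v$. By (\ref{prob}) and the prime ideal theorem, for large $B$ the expectation of $\log\N\mathfrak s_v$ is at most
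$$2d\sum_{\N\p\leq B^\gamma}\frac{\log\N\p}{\N\p}\leq3d\gamma\log B=\frac18\cdot\frac{\log B}{4(n+2)}.$$
Let $A$ be the set of $v\in\Lambda$ such that $\N\mathfrak s_v\leq B^{1/(4(n+2))}$. By Markov's inequality each $v$ lies outside $A$ with probability at most $1/8$. By the same inequality, $A$ has density less than $1/2$ with probability at most $1/4$.

{\em Dependent characters.} Suppose that the $N_v$ are pairwise coprime, but $A$ is not $r$-independent. Then some ideal $\q\neq\O$ dividing a product of at most $n+2$ of the $\mathfrak s_v$, for distinct $v\in A$, satisfies $\varphi(\q)=0$. This ideal is square-free, divides $F(m)$, and has norm at most $B^{1/4}$. It has $w\leq1/\eta$ prime factors, all with norms in $[B^\eta,B]$.

Since the $\ell_j$ are unramified in $k$, the extension $k(\sqrt{\ell_1},\ldots,\sqrt{\ell_L})$ of $k$ has Galois group $\widehat\Gamma$, and $\varphi(\p)$ is the Frobenius element at $\p$. Chebotarev's density theorem and partial summation give, for every $\psi\in\widehat\Gamma$,
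$$\sum_{\substack{B^\eta\leq\N\p\leq B\\ \varphi(\p)=\psi}}\frac1{\N\p}=2^{-L}\log(1/\eta)+o(1).$$
The first $w-1$ prime factors of $\q$ determine the value of $\varphi$ on the last one. Hence for fixed $w$ the sum of $1/\N\q$ over all possible $\q$ is at most $2^{-L}(\log(1/\eta))^w+o(1)$. By (\ref{prob}) with $Q=F$, and by (\ref{L}), the third event has probability at most $1/4+o(1)$.

With probability at least $1/2-o(1)$ none of the three events occurs. \hfill$\Box$

\medskip

\noindent{\em Proof of Theorem} \ref{main}. Let $\mathcal D$ be the finite set of tuples $(v_1,\ldots,v_n;a_1,\ldots,a_n)$, where the $v_i\in\Lambda$ are affinely independent and $a_i\in\Gamma$.

Let $\bf G$ be admissible, let $B$ be large, and let $m$ be as in Proposition \ref{good}. The function $v\mapsto N_v=Q_v(m)$ is affine, and $N_v\equiv1\bmod M$, so we are in the setting of Section \ref{s2}. There are at most $2^\nu$ possibilities for the signs of $N_v$ at the real places. Thus there is an $r$-independent set of density at least $\delta$ on which these signs are constant. Applying Proposition \ref{ramsey} to this set, we obtain an element of $\mathcal D$ such that $m$ satisfies (i), (ii) and (iii) for
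\begin{equation}\label{P}
Q_i=Q_{v_i},\qquad P_i=a_iQ_{v_i}.
\end{equation}
For (i), note that $N_v$ has at most $(\nu d+1)/\eta$ prime factors, since each of them has norm at least $B^\eta$. The condition on the $a_i$ is (\ref{hilb}).

For each large $B$, some element of $\mathcal D$ is obtained from at least
$$\frac{\#\mathcal S}{3\,\#\mathcal D}\geq B^{\nu s}(\log B)^{-\kappa-1}$$
points $m$. As $\mathcal D$ is finite, one and the same element has this property for infinitely many $B$. Choose such an element, and let ${\bf P}({\bf G})\in V^n$ be the corresponding tuple (\ref{P}). It satisfies the conclusion of the theorem with $C=\max\{\kappa+1,(\nu d+1)/\eta\}$.

Let $\mathcal M$ be the set of all the tuples ${\bf P}({\bf G})$. Since the $v_i$ are affinely independent, the tuple (\ref{P}) and the element of $\mathcal D$ determine $\bf G$. Hence the fibres of ${\bf G}\mapsto{\bf P}({\bf G})$ have at most $\#\mathcal D$ elements. Moreover, $|{\bf P}({\bf G})|\ll|{\bf G}|$, with a constant independent of $\bf G$. Lemma \ref{adm} now shows that $\mathcal M$ has positive lower density. \hfill$\Box$

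\subsection*{Equation $x^2-ay^2=P(t)$}

This equation is not covered by Corollary \ref{conic}. However, if we vary $a$, the large prime factors impose only linear conditions, and the polynomial can be kept fixed. Any such surface with a $k$-point on a smooth affine fibre can be normalised so that $P(0)=1$.

\begin{prop}\label{chat}
Let $P(t)\in k[t]$ be a polynomial of degree $d\geq1$ in one variable such that $P(0)=1$. There is a subgroup $\Delta\subset k^\times$, of index bounded in terms of $d$ and $\nu$, such that for every $a\in\Delta$ the $k$-points of the surface $x^2-ay^2=P(t)$ are Zariski dense.
\end{prop}
{\em Proof.} After scaling $t$ we can assume that $P\in\O[t]$. For $j\geq2\nu d$ apply Lemma \ref{sieve} with $F=P$, $\kappa=\nu d$, $M=j!$ and $m^0=0$. We obtain distinct elements $m_j\in\O$ such that $P(m_j)\equiv1\bmod j!$ and $P(m_j)$ has at most $\rho$ prime factors, where $\rho$ depends only on $\nu d$.

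A given $a\in k^\times$ is a unit at these primes when $j$ is large. Its Legendre symbols at them, in a fixed order and completed by $1$'s if necessary, form a vector in $\{\pm1\}^\rho$. The limit of these vectors along a fixed non-principal ultrafilter defines a homomorphism $k^\times\to\{\pm1\}^\rho$. Let $\Delta$ be the group of totally positive elements of its kernel. Its index is at most $2^{\rho+\nu}$.

Let $a\in\Delta$. For infinitely many $j$, the element $a$ is a local square at every prime dividing $P(m_j)$. For all large $j$, the element $P(m_j)$ is a local square at the primes above $2$ and at the primes where $a$ is not a unit. Thus the smooth conic $x^2-ay^2=P(m_j)z^2$ is everywhere locally soluble, and so is isomorphic to $\P^1_k$, for infinitely many $j$. \hfill$\Box$

\end{document}
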